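\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}

\begin{document}

\title[Lattice envelopes of random groups]{On the lattice envelopes and the measure equivalence class of random groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all lattice envelopes of a random group in Gromov's model at any density strictly between $1/3$ and $1/2$: each is the semidirect product of a compact group with the lattice. We also prove that these hyperbolic groups are superrigid for measure equivalence. Both results come from a cocycle superrigidity theorem. Over any ergodic probability measure preserving action, every cocycle from the random group to itself is cohomologous to the identity or to the trivial homomorphism.
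\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $\Gamma$ be a countable group. By a \emph{lattice envelope} of $\Gamma$ we mean a locally compact second countable group in which $\Gamma$ is a lattice. Bader, Furman and Sauer~\cite{BFS15,BFS20} sorted the envelopes of a large class of groups, among them all non-elementary hyperbolic groups, into three types. Up to finite index and compact kernels, an envelope is a semi-simple Lie group, or has an $S$-arithmetic origin, or is totally disconnected. Their theorem leaves the third type undetermined. We determine all envelopes of a random group of density greater than $1/3$.

We work in Gromov's density model. Fix $k\ge 2$ and $0<d<1/2$. Let $R$ consist of $\lfloor (2k-1)^{d\ell}\rfloor$ independent, uniformly distributed, cyclically reduced words of length $\ell$, and let $\Gamma=\langle a_1,\dots,a_k\mid R\rangle$. A property holds \emph{asymptotically almost surely} (a.a.s.) if its probability tends to $1$ as $\ell\to\infty$. By theorems of Gromov and Ollivier (\cite{Gro93,Oll04,Oll07}, see also~\cite[\S I.2 and \S I.3]{Oll05}), there is a constant $C$ such that a.a.s.
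\begin{enumerate}[label=($\dagger$\arabic*)]
\item\label{tf} $\Gamma$ is torsion-free and non-elementary hyperbolic, so that all its non-trivial conjugacy classes are infinite, and
\item\label{hyp} the word metric of $\Gamma$ is $C\ell$-hyperbolic, and
\item\label{iso} every word of length $n$ that is trivial in $\Gamma$ bounds a van Kampen diagram with at most $Cn/\ell$ faces.
\end{enumerate}
In the statements below $\Gamma$ is the random group at a fixed density $1/3<d<1/2$.

\begin{theorem}\label{thm: main}
A.a.s., every lattice envelope $G$ of $\Gamma$ has a compact open normal subgroup $K$ such that $G=K\rtimes\Gamma$.
\end{theorem}

Every such semidirect product is an envelope, so this is a complete classification. Margolis, Shepherd, Stark and Woodhouse~\cite[\S1.5]{MSSW} conjectured that random groups are \emph{graphically discrete}: any connected locally finite graph on which they act properly and cocompactly has a compact-by-discrete automorphism group. Theorem~\ref{thm: main} proves the conjecture at our densities.

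\begin{corollary}
A.a.s., whenever $\Gamma$ acts properly and cocompactly on a connected locally finite graph $Y$, we have $\Aut(Y)=K\rtimes\Gamma$ with $K$ compact.
\end{corollary}

Earlier results of this kind for hyperbolic groups mostly exploit a special boundary: a topologically rigid one~\cite{KK00}, a Sierpi\'nski carpet~\cite{MSSW}, or a sphere~\cite{BFS20,MSSW}. For spheres the question reduces to the Hilbert--Smith conjecture, a proof of which has been announced in~\cite{HS}. The boundary of a random group is the Menger curve~\cite{DGP}, whose homeomorphism group is too large for such arguments.

Our method also gives a stronger form of rigidity. Two countable groups are \emph{measure equivalent} if they admit a \emph{coupling}. This is a non-zero standard measure space with commuting measure preserving actions of the two groups, each having a fundamental domain of finite measure. We abbreviate ``probability measure preserving'' to p.m.p.

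\begin{theorem}\label{thm: ME}
A.a.s., the following statements hold.
\begin{enumerate}
\item Every countable group that is measure equivalent to $\Gamma$ has a homomorphism to $\Gamma$ with finite kernel and image of finite index.
\item Consider a free ergodic p.m.p.\ action of $\Gamma$ and a free ergodic p.m.p.\ action of any countable group. If they are stably orbit equivalent, or if their crossed product von Neumann algebras are isomorphic, then they are virtually conjugate.
\item Every homomorphism from a finite index subgroup of $\Gamma$ to $\Gamma$ is trivial or is the restriction of an inner automorphism. In particular, $\Out(\Gamma)$ is trivial and $\Gamma$ is its own abstract commensurator.
\end{enumerate}
\end{theorem}

Property (1) is called measure equivalence superrigidity. It is known for mapping class groups~\cite{Kida}, for $\Out(F_n)$~\cite{GH} and for generalized Higman groups~\cite{HH}, apart from small cases. To our knowledge it was not known for any infinite hyperbolic group. A precursor of (3) is the isomorphism rigidity of generic one-relator groups~\cite{KSS}.

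Both theorems are deduced from the next one. We let groups act on probability spaces from the right. A \emph{cocycle} is then a measurable map $c\colon\Omega\times\Gamma\to\Gamma$ with $c(\omega,\gamma\gamma')=c(\omega,\gamma)c(\omega\gamma,\gamma')$ almost everywhere. No integrability is assumed.

\begin{theorem}\label{thm: cocycle}
A.a.s., the following holds. For every p.m.p.\ action of $\Gamma$ on a standard probability space $(\Omega,\mu)$ and every cocycle $c\colon\Omega\times\Gamma\to\Gamma$ there are a measurable map $b\colon\Omega\to\Gamma$ and an invariant measurable map $\varepsilon\colon\Omega\to\{0,1\}$ such that, almost everywhere,
\[
c(\omega,\gamma)=b(\omega)\,\gamma^{\varepsilon(\omega)}\,b(\omega\gamma)^{-1}.
\]
\end{theorem}

Here is the idea. We cut relators into three pieces. After a change of $c$ in its cohomology class, a typical relator $r$ is sent to a small geodesic triangle, and we ask whether $r$ itself occurs in a diagram filling this triangle. If it rarely does, the cocycle cannot tell relators from arbitrary words, and it is trivial. If it often does, the face labelled $r$ touches all three sides of the triangle. This nearly determines its position, and these positions produce the map $b$. One cannot take a union bound over cocycles, since they take new values at every point of $\Omega$. We take a union bound only over the values on the pieces at a single point. This succeeds because, for $d>1/3$, there are far more relators than pieces.

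Several ingredients are borrowed. The cutting of relators and Lemma~\ref{lem: gap} go back to the proof of property (T) at these densities~\cite{Zuk,KK13}. The count of determined letters in Step~3 is a relative version of Ollivier's argument~\cite{Oll04}. Step~4 adapts the energy method of~\cite{Gro03,IN}. The plan of first bounding lengths and then counting diagrams appears, for systems of equations, in~\cite{KS}. The passage from an invariant vector to a conjugacy of cocycles is familiar from~\cite{Fur07}, and Section~\ref{sec: cases} follows Furman's method~\cite{Fur99,Fur01}.

We do not settle the conjecture of~\cite{MSSW} for $d\le 1/3$ or in the few-relator model. In Theorem~\ref{thm: cocycle} some lower bound on the density is necessary.

\begin{example}
For $d<1/6$ the random group is cubulated~\cite{OW}, hence virtually special~\cite{Agol}. So a finite index subgroup maps onto $\bbZ$, and thus onto an infinite cyclic subgroup of $\Gamma$. This violates the conclusions of Theorem~\ref{thm: ME}(3) and Theorem~\ref{thm: cocycle}.
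\end{example}

\section{Proof of Theorem~\ref{thm: cocycle}}\label{sec: proof}

Throughout, $\ell$ is large and $C$ denotes positive constants that depend only on $k$ and $d$. We write $|g|$ for the word length of $g\in\Gamma$ and $|x-y|$ for the distance in a metric space. We put
\[
q=2k-1,\qquad m=\lceil\log^9\ell\rceil .
\]
Let $\calC$ be the set of cyclically reduced words of length $\ell$, and let $W$ be the set of reduced words of length at most $m\ell$. Steps~1--3 establish properties of $R$ that hold a.a.s.\ and do not refer to a cocycle. The remaining steps are deterministic.

\subsubsection*{Step~1: Cutting relators into three pieces.}

Write $\ell=\ell_0+\ell_1+\ell_2$ with $|\ell_i-\ell/3|<1$, where $i\in\bbZ/3\bbZ$. Let $S_i$ be the set of reduced words of length $\ell_i$ that begin and end with $a_1$. The words $s_0s_1s_2$ with $s_i\in S_i$ lie in $\calC$. We call them \emph{special}, and we call the $s_i$ their \emph{pieces}. Up to constant factors, $|\calC|$ is $q^\ell$ and $|S_i|$ is $q^{\ell/3}$. Once we condition on which relators are special, these are independent and uniformly distributed in $S_0\times S_1\times S_2$.

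Let $N$ be the number of special relators, let $\bbE_r$ denote the average over them, and let $\nu_i$ be the distribution of the piece $s_i$ under this average. When an index $i$ is fixed, we call it a \emph{corner} and write
\[
(s,t,u)=(s_{i-1},s_i,s_{i+1}).
\]
For a special relator we have $stu=1$ in $\Gamma$.

\begin{lemma}\label{lem: link}
There is $\theta>0$ such that, with $\lambda=e^{-\theta\ell}$, the following hold a.a.s. The relators are distinct and $N\ge q^{d\ell}/C$. Every $x\in S_i$ is the $i$-th piece of at least $1/\lambda$ special relators, and $\bigl|\nu_i(x)|S_i|-1\bigr|\le\lambda$. For all maps $\phi$ on $S_{i-1}$ and $\chi$ on $S_i$ with values in a Hilbert space,
\begin{equation}\label{eq: mixing}
\bigl|\bbE_r\langle\phi(s),\chi(t)\rangle-\langle\bbE_r\phi(s),\bbE_r\chi(t)\rangle\bigr|\le\lambda\,\|\phi\|_{L^2(\nu_{i-1})}\|\chi\|_{L^2(\nu_i)}.
\end{equation}
\end{lemma}

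\begin{proof}
The relators are distinct because $2d<1$. The other counting statements follow from Chernoff's inequality, since $N/|S_i|\ge q^{(d-1/3)\ell}/C$. Let $Z$ be the $S_{i-1}\times S_i$ matrix that counts the special relators with given $(s,t)$. It is a sum of $N$ independent, uniformly placed matrix units. The matrix Bernstein inequality~\cite[Theorem~1.6]{Tropp} applies with variance parameter at most $CNq^{-\ell/3}$ and gives $\|Z-\bbE Z\|\le\ell(Nq^{-\ell/3})^{1/2}$ a.a.s. This is~\eqref{eq: mixing} with the means and norms taken for the uniform measures, and with constant $C\ell(q^{\ell/3}/N)^{1/2}$. Passing to the measures $\nu_i$ adds an exponentially small error.
\end{proof}

The \emph{link} at the corner $i$ is $V_i=S_{i-1}\sqcup S_i$ with the measure $\frac12(\nu_{i-1}+\nu_i)$. We write $\bbE_y$ for the average over $y\in V_i$. Every map $\Phi$ from $V_i$ to a Hilbert space satisfies
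\begin{equation}\label{eq: poincare}
\bbE_r\|\Phi(s)-\Phi(t)\|^2\ge 2(1-\lambda)\bigl(\bbE_y\|\Phi(y)\|^2-\|\bbE_y\Phi(y)\|^2\bigr).
\end{equation}
Indeed, we may assume $\bbE_y\Phi(y)=0$. Then the means of $\Phi$ on the two halves of $V_i$ are opposite, and~\eqref{eq: mixing} applies.

Let $\Gamma^+<\Gamma$ be the subgroup, of index at most $2$, represented by words of even length. For a unitary representation $\pi$ of $\Gamma$ put $P_i=\sum_{x\in S_i}\nu_i(x)\pi(x)$.

\begin{lemma}\label{lem: gap}
If $\pi$ has no non-zero $\Gamma^+$-invariant vector, then $\|P_i\|\le4\lambda$.
\end{lemma}

\begin{proof}
We first check that the subgroup $H$ of the free group generated by $S_iS_i^{-1}$ contains all words of even length. Two reduced words that begin with $a_1$ and have the same length $3$ or $4$ can be completed to elements of $S_i$ by a common suffix. So those of length $3$ lie in one right coset $x$ of $H$, and those of length $4$ lie in one right coset $x'$. Every letter occurs as the last letter of such a word of length $4$. Hence every letter takes $x$ to $x'$, and therefore also $x'$ to $x$. Thus words of even length act trivially on the cosets.

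For a triple of vectors $\phi=(\phi_0,\phi_1,\phi_2)$ put $(M\phi)_i=\frac12(P_i\phi_{i+1}+P_{i-1}^*\phi_{i-1})$. The operator $M$ is a self-adjoint contraction, and
\[
2\langle(1-M)\phi,\phi\rangle=\sum_i\bbE_r\|\phi_i-\pi(s_i)\phi_{i+1}\|^2 .
\]
Apply~\eqref{eq: poincare} to $\Phi(s)=\pi(s)^{-1}\phi_{i-1}$, $\Phi(t)=\pi(t)\phi_{i+1}$, use $stu=1$, and sum over $i$. This gives $1-M\ge(1-\lambda)(1-M^2)$, so the spectrum of $M$ lies in $[-1,2\lambda]\cup\{1\}$. If $M\phi=\phi$, then each $\phi_i$ is fixed by $S_iS_i^{-1}$, hence vanishes. So $M\le2\lambda$. Testing this on triples with two unit vectors and one zero entry gives the claim.
\end{proof}

\subsubsection*{Step~2: Comparing relators with arbitrary words.}

A \emph{test} assigns to each special word $r$ a collection of subsets of $\calC\setminus\{r\}$, each with at most $m$ elements. These are the \emph{certificates} of $r$. The word $r$ \emph{passes} the test if one of its certificates is contained in $R$.

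\begin{lemma}\label{lem: sampling}
Fix a family of at most $\exp(\ell^2q^{\ell/3})$ tests that does not depend on $R$. A.a.s., for every test in the family, the proportion $\hat p$ of special relators that pass and the proportion $p$ of all special words that pass satisfy $\hat p\le p+1/\ell$.
\end{lemma}

\begin{proof}
We condition on which relators are special, assuming $N\ge q^{d\ell}/C$, and on the values of the others. Choose a uniformly random set $I$ of $n=\lfloor N/(2m\ell)\rfloor$ indices of special relators. Let $\hat p_I$ be the proportion of the relators indexed by $I$ that have a certificate among the relators not indexed by $I$.

Given $I$ and the relators not indexed by $I$, the number $\hat p_I$ is an average of $n$ independent indicators. Their mean is at most $p$, whatever the remaining relators are. By Hoeffding's inequality, the probability that $\hat p_I>p+1/(4\ell)$ for some test is at most $\exp(\ell^2q^{\ell/3}-n/(8\ell^2))$.

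Now fix $R$, and suppose that some test has $\hat p>p+1/\ell$. Given that a passing relator is indexed by $I$, a fixed certificate of it avoids $I$ with probability at least $1-mn/N$. So the mean of $\hat p_I$ over $I$ exceeds $p+1/(2\ell)$, and $\hat p_I>p+1/(4\ell)$ with probability at least $1/(4\ell)$. Such $R$ therefore have probability at most $4\ell\exp(\ell^2q^{\ell/3}-n/(8\ell^2))$. This tends to $0$ because $d>1/3$.
\end{proof}

\subsubsection*{Step~3: Diagrams in which one piece is generic.}

Each face of a van Kampen diagram will carry a label in $\calC$, together with a base vertex and an orientation from which the label is read. Every edge has two sides, each belonging to a face or to the boundary cycle. A diagram is \emph{reduced} if the two sides of an edge never occupy the same position in two faces with the same label. Diagrams with the least number of faces are reduced.

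Fix a corner $i$, words $\alpha,\beta\in W$ and a special word $r$ with pieces $(s,t,u)$. A diagram is \emph{admissible} for $(\alpha,\beta,s,t,u)$ if it is reduced, has at most $m$ faces, and its boundary cycle consists of a path labelled $\alpha\beta$ followed by a path $g$ that is a geodesic in the $1$-skeleton of the diagram. Its \emph{support} is the set of its face labels other than $r$. It is \emph{defective} if it has a face labelled $r$ whose piece $u$ does not meet $g$.

\begin{lemma}\label{lem: generic}
A.a.s., for all $i,\alpha,\beta,s,t$, the proportion of $u\in S_{i+1}$ for which there is a defective admissible diagram with support in $R$ is at most $1/\ell$.
\end{lemma}

\begin{proof}
An admissible diagram has at most three vertices of degree $1$, since its face labels are cyclically reduced and its three boundary paths do not backtrack. Cut its $1$-skeleton at the vertices of degree other than $2$, at the ends of the three boundary paths, at the base vertices of faces, and at the ends of the pieces of faces labelled $r$. By Euler's formula this leaves at most $Cm$ arcs. So, if we forget the labels but keep the boundary paths, base vertices and orientations, there are at most $(m\ell)^{Cm}=e^{o(\ell)}$ \emph{shapes} of admissible diagrams.

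Let $U$ be a list of $\ell^4$ independent uniform elements of $S_{i+1}$, chosen independently of $R$. For now fix $U$ and $\alpha,\beta,s,t$, and consider the admissible diagrams for all $u\in U$.

\smallskip\noindent
\emph{Claim.} For each $Q\subset\calC$ with $|Q|\le m^3$ there are sets $\calT_j(Q)\subset\calC^j$, $1\le j\le m$, that do not depend on $R$ and have the following properties. First, $|\calT_j(Q)|\le e^{o(\ell)}(2q^{\ell/2})^j$. Second, if the support of one of our diagrams is not contained in $Q$, then for some $j$ it contains $j$ distinct words outside $Q$ that form a tuple in $\calT_j(Q)$.

\smallskip
Take such a diagram. Call a face \emph{new} if its label is not in $Q\cup\{r\}$. Call a side of an edge \emph{known} if it belongs to a face that is not new, or to the path $\alpha\beta$. Among the edges with a side in a new face, let $E_{\rm new}$, $E_{\rm kn}$ and $E_g$ count those whose other side is in a new face, is known, and is in $g$, respectively. If there are $F$ new faces, then $\ell F=2E_{\rm new}+E_{\rm kn}+E_g$. The sum modulo $2$ of $g$ and the boundaries of all new faces has $\operatorname{length}(g)-E_g+E_{\rm kn}$ edges, and it contains a path joining the ends of $g$. As $g$ is a geodesic, $E_g\le E_{\rm kn}$. Hence
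\[
E_{\rm new}+E_{\rm kn}\ge\ell F/2 .
\]

Let $\rho_1,\dots,\rho_h$ be the labels of the new faces, ordered so that their multiplicities satisfy $n_1\ge\dots\ge n_h$. Order their letters lexicographically, first by word and then by position. Call a letter of $\rho_a$ \emph{determined} if, in some face labelled $\rho_a$, the other side of its edge is known or is an earlier letter. Let $\delta_a$ be the number of determined letters of $\rho_a$. Since the diagram is reduced, each edge counted by $E_{\rm new}$ or $E_{\rm kn}$ has a side that is a determined letter. So $\sum_an_a(\delta_a-\ell/2)\ge0$. By partial summation there is $j\ge 1$ with $\delta_1+\dots+\delta_j\ge j\ell/2$.

There are $e^{o(\ell)}$ choices for $u$, the shape, the labels of the faces that are not new, and the indices $a$ of the new faces. Given these, write down $\rho_1,\dots,\rho_j$ letter by letter. A determined letter has at most one possible value. Any other letter has at most $q$ values, or $q+1$ at the start of a word. This leaves at most $(2q^{\ell/2})^j$ tuples and proves the claim.

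\smallskip
Let $Q_*$ be the union of those supports that are contained in $R$. If $|Q_*|>m^3$, we can apply the claim $m^2$ times, starting from $Q=\emptyset$ and adding the resulting tuple to $Q$ each time. Any $n$ given distinct words all lie in $R$ with probability at most $(Cq^{(d-1)\ell})^n$. Therefore $|Q_*|>m^3$ has probability at most
\[
\Bigl(\sum_{j=1}^m e^{o(\ell)}\bigl(Cq^{(d-1/2)\ell}\bigr)^j\Bigr)^{m^2}\le e^{-m^2\ell/C}.
\]
There are at most $e^{Cm\ell}$ choices of $(\alpha,\beta,s,t)$. So a.a.s.\ $|Q_*|\le m^3$ for all of them.

Moreover, a.a.s.\ the subwords of length $\lceil\sqrt\ell\,\rceil$ at different places of the words $u^{\pm1}$, $u\in U$, are pairwise distinct. Indeed, there are at most $\ell^{10}$ pairs of places, and each pair agrees with probability at most $Cq^{-\sqrt\ell}$.

Assume that both events hold. Consider a defective diagram for some $u\in U$ with support in $R$, and a face labelled $r$ whose piece $u$ misses $g$. This piece contains one of our arcs of length at least $\ell/(Cm)\ge\lceil\sqrt\ell\,\rceil$. Up to inversion, the other side of the arc reads a subword of $\alpha$, $\beta$, $s$, $t$, $u$ or a word of $Q_*$. It cannot be a subword of $u$, because the diagram is reduced and $U$ has no repeated subwords. The other words have total length at most $\ell^2$, and each of their subwords of length $\lceil\sqrt\ell\,\rceil$ occurs, up to inversion, in at most one member of $U$. Thus a.a.s., for all $\alpha,\beta,s,t$, at most $\ell^2$ members of $U$ have a defective diagram with support in $R$.

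If $R$ violates the lemma for some $\alpha,\beta,s,t$, then, with conditional probability close to $1$, at least $\ell^3/2$ members of $U$ have such a diagram. So the probability of a violation tends to $0$.
\end{proof}

We can now name the tests that we need. To a corner $i$ and maps $\alpha\colon S_{i-1}\to W$ and $\beta\colon S_i\to W$ we attach two tests. A set $Q\subset\calC\setminus\{r\}$ with $|Q|\le m$ is a certificate of $r$
\begin{itemize}
\item for the \emph{length test}, if $\alpha(s)\beta(t)$ is equal in $\langle a_1,\dots,a_k\mid Q\rangle$ to a word of length at most $\ell\log^2\ell$;
\item for the \emph{defect test}, if $Q$ is the support of a defective admissible diagram for $(\alpha(s),\beta(t),s,t,u)$.
\end{itemize}
There are at most $\exp(Cm\ell q^{\ell/3})$ such tests, so Lemma~\ref{lem: sampling} applies to them. From now on we fix $R$ satisfying \ref{tf}--\ref{iso} and the conclusions of Lemmas~\ref{lem: link}, \ref{lem: sampling} and~\ref{lem: generic}. In particular,
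\begin{equation}\label{eq: defect}
\text{each defect test is passed by at most $2N/\ell$ special relators.}
\end{equation}

\subsubsection*{Step~4: Using~\ref{hyp} to shorten the cocycle.}

Put $D=\ell\log\ell$. For a scale $T\ge D$ let $\psi(x)=1-e^{-x^2/T^2}$. We use this bounded function in place of $x^2$ because cocycles need not be integrable. Note that $\sqrt\psi$ is increasing and $(1/T)$-Lipschitz on $[0,\infty)$.

\begin{lemma}\label{lem: center}
For a map $f\colon V_i\to\Gamma$ put
\[
A=\bbE_r\,\psi(|f(s)-f(t)|),\qquad B=\min_{o\in\Gamma}\ \bbE_y\,\psi(|o-f(y)|).
\]
Then $2B\le\frac54A+CA^2+CD^2/T^2$.
\end{lemma}

\begin{proof}
We first replace $\Gamma$ by a finite metric tree, in which $o$ may be any point, and show that
\begin{equation}\label{eq: tree}
2B\le\tfrac98A+CA^2 .
\end{equation}
Rescale so that $T=1$. The kernel $e^{-|x-x'|}$ is positive definite on a tree, and $\psi(x)\le2(1-e^{-x})\le3\sqrt{\psi(x)}$. So~\eqref{eq: poincare} gives
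\[
B\le\bbE_y\bbE_z\,\psi(|f(y)-f(z)|)\le C\sqrt A .
\]
Let $o$ realize the minimum $B$, and put $x_y=|o-f(y)|$. For each branch $j$ of the tree at $o$, let $\tau_j$ be the integral of $x_ye^{-x_y^2}$ over those $y$ for which $f(y)$ lies in that branch. Moving $o$ into the branch cannot lower the average, so $\tau_j\le\sum_{j'\ne j}\tau_{j'}$. The $\tau_j$ are therefore the side lengths of a closed, possibly degenerate, plane polygon: there are unit vectors $v_j\in\bbR^2$ with $\sum\tau_jv_j=0$. Put $\phi(y)=x_yv_j$ if $f(y)$ lies in the branch $j$, and $\phi(y)=0$ if $f(y)=o$. Then $\|\phi(y)-\phi(z)\|\le|f(y)-f(z)|$. The unit vectors
\[
\Phi(y)=e^{-x_y^2}\bigoplus_{n\ge0}\sqrt{2^n/n!}\;\phi(y)^{\otimes n}
\]
satisfy $\langle\Phi(y),\Phi(z)\rangle=e^{-\|\phi(y)-\phi(z)\|^2}$, so $\bbE_r\|\Phi(s)-\Phi(t)\|^2\le2A$. The components of $\bbE_y\Phi(y)$ in degrees $0$ and $1$ are $1-B$ and $0$. The part of $\Phi(y)$ in degrees $\ge2$ has norm at most $\min(1,\sqrt2\,x_y^2)\le3\psi(x_y)$. Hence $\|\bbE_y\Phi(y)\|^2\le(1-B)^2+9B^2$, and~\eqref{eq: poincare} yields
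\[
A\ge(1-\lambda)(2B-10B^2).
\]
If $A$ is below a suitable constant, then $B\le1/100$ and so $2B\le\frac98A$. Otherwise $2B\le2\le CA^2$. This proves~\eqref{eq: tree}.

Now let $f$ take values in $\Gamma$, and let $Y=f(V_i)$; we may assume $|Y|\ge2$. Let $(y|z)$ be the Gromov product at the identity. By~\ref{hyp} we have $(x|z)\ge\min((x|y),(y|z))-\delta$ with $\delta=C\ell$. Frink's chain construction~\cite[\S2.2]{BS} gives a metric $\rho$ on $Y$ with
\[
2^{-(y|z)/\delta}\le\rho(y,z)\le4\cdot2^{-(y|z)/\delta}\qquad(y\ne z).
\]
By the theorem of Fakcharoenphol, Rao and Talwar~\cite{FRT} there is a random ultrametric $\rho'\ge\rho$ on $Y$ whose expectation is at most $C\log|Y|\cdot\rho\le C\ell\rho$. For $y\ne z$ put $(y|z)'=\max(0,-\delta\log_2\rho'(y,z))$, which is at most $(y|z)$. Put $(y|y)'=|y|$. Take a segment of length $|y|$ for each $y\in Y$, and glue the segments of $y$ and $z$ along their initial parts of length $(y|z)'$. The result is a tree containing $Y$, with metric $|y-z|'=|y|+|z|-2(y|z)'$.

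The excess $\Delta(y,z)=|y-z|'-|y-z|$ is non-negative, and $2^{\Delta/(2\delta)}\le4\rho'/\rho$ off the diagonal. So we can choose $\rho'$ such that $\bbE_r\,2^{\Delta(f(s),f(t))/(2\delta)}\le C\ell$. Jensen's inequality then gives $\bbE_r\,\Delta(f(s),f(t))^2\le CD^2$. If $A'$ and $B'$ denote the quantities $A$ and $B$ computed in the tree, it follows that
\[
\sqrt{A'}\le\sqrt A+CD/T .
\]
Let $o'$ be the point at height $h$ on the segment of $z$. Let $o\in\Gamma$ be the vertex at distance $\lfloor h\rfloor$ from the identity on a geodesic to $z$. For $y\in Y$ we have $|o'-y|'=h+|y|-2\min(h,(z|y)')$ and $(o|y)\ge\min(h-1,(z|y))-\delta$. So $|o-y|\le|o'-y|'+2\delta+2$, and
\[
\sqrt B\le\sqrt{B'}+CD/T .
\]
These two estimates and~\eqref{eq: tree} for $A',B'$ give the lemma.
\end{proof}

Until the end of Step~6 we fix an \emph{ergodic} p.m.p.\ action on $(\Omega,\mu)$ and a cocycle $c$. Given measurable maps $b_0,b_1,b_2\colon\Omega\to\Gamma$, put
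\[
c_i(\omega,x)=b_i(\omega)^{-1}c(\omega,x)\,b_{i+1}(\omega x)\qquad(x\in S_i).
\]

\begin{proposition}\label{prop: short}
The maps $b_i$ can be chosen so that, for all $i$ and all $0<L\le\ell^2$,
\[
(\mu\times\nu_i)\{(\omega,x): |c_i(\omega,x)|>L\}\le CD^2/L^2 .
\]
\end{proposition}

\begin{proof}
Let $\calE_i$ be the integral of $\psi(|c_i|)$ with respect to $\mu\times\nu_i$, and let $\calE=\calE_0+\calE_1+\calE_2$. Choose a corner $i$ with $\calE_{i+1}\le\calE/3$. For $\omega\in\Omega$ define $f\colon V_i\to\Gamma$ by
\[
f(s)=c(\omega,s^{-1})\,b_{i-1}(\omega s^{-1}),\qquad f(t)=c(\omega,t)\,b_{i+1}(\omega t).
\]
Let $A(\omega)$ and $B(\omega)$ be as in Lemma~\ref{lem: center}, and replace $b_i(\omega)$ by a minimizing point $o$. This can be done measurably, since there are only countably many maps $f$. The replacement does not change $\calE_{i+1}$, and it turns $\calE_{i-1}+\calE_i$ into $\int2B\,d\mu$.

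For a special relator we have $f(t)^{-1}f(s)=c_{i+1}(\omega t,u)$. Hence $A=\bbE_r\,\pi(t)h_u$, where $h_u=\psi(|c_{i+1}(\cdot,u)|)$ and $\pi$ is the representation on $L^2(\Omega)$. In particular $\int A\,d\mu=\calE_{i+1}$. Put $\bar h=\bbE_rh_u$. Pairing $A$ with a unit vector and using~\eqref{eq: mixing} at the corner $i+1$, we get $\|A-P_i\bar h\|_2\le\lambda\sqrt\calE$. By ergodicity, the projection of $\bar h$ to the $\Gamma^+$-invariant functions is bounded by $2\calE$. Applying Lemma~\ref{lem: gap} to their orthogonal complement, we obtain $\|A\|_2\le2\calE+5\lambda\sqrt\calE$. By Lemma~\ref{lem: center}, the new value of $\calE$ is at most
\[
\tfrac34\calE+C\calE^2+C\lambda^2\calE+CD^2/T^2 .
\]

The infimum $\calE_*$ of $\calE$ over all choices of the $b_i$ therefore satisfies $\frac14\calE_*\le C\calE_*^2+C\lambda^2\calE_*+CD^2/T^2$. By dominated convergence, $\calE_*\to0$ as $T\to\infty$. So for some large $T\ge\ell^2$ we have $\calE_*\le CD^2/T^2$, and we choose the $b_i$ with $\calE\le 2CD^2/T^2$. Since $\psi(L)\ge L^2/(2T^2)$ for $L\le T$, Markov's inequality finishes the proof.
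\end{proof}

We fix such maps $b_i$ and put $L=\ell\log^5\ell$. Choose a geodesic word for every element of $\Gamma$, and let $w_i(\omega,x)$ be the word chosen for $c_i(\omega,x)$. Call this word \emph{long} if its length exceeds $L$. It is long with probability at most $C\log^{-8}\ell$.

A point $\omega$ and a special relator $r=s_0s_1s_2$ give the \emph{triangle} with sides
\[
w_0(\omega,s_0),\qquad w_1(\omega s_0,s_1),\qquad w_2(\omega s_0s_1,s_2).
\]
The product of the sides is trivial in $\Gamma$. If no side is long, we fill the triangle by a diagram with the least number of faces, chosen as a function of the three sides. By~\ref{iso} it has at most $m/2$ faces. We say that $r$ \emph{reappears at $\omega$} if no side is long and this diagram has a face labelled $r$. Let $\eta$ be the probability of this event, for $\omega$ distributed by $\mu$ and $r$ a uniform special relator.

For $\varepsilon\in\{0,1\}$ let $\Sigma_\varepsilon$ be the space $\Omega\times\Gamma$, equipped with the product of $\mu$ and counting measure and with the measure preserving action
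\[
(\omega,v)\gamma=(\omega\gamma,\ c(\omega,\gamma)^{-1}v\gamma^\varepsilon).
\]
We will find a non-zero $\Gamma^+$-invariant vector in $L^2(\Sigma_0)$ if $\eta\le\log^{-4}\ell$, and in $L^2(\Sigma_1)$ otherwise.

\subsubsection*{Step~5: The case where relators rarely reappear.}

Assume $\eta\le\log^{-4}\ell$. A \emph{pattern} of length $n$ is a sequence $i_0,\dots,i_n$ in $\bbZ/3\bbZ$ with distinct consecutive terms. It defines a random path. Choose $\omega$ according to $\mu$, and choose independent labels $g_1,\dots,g_n$ as follows. If the $j$-th step goes forward, from $i$ to $i+1$, then $g_j$ has law $\nu_i$. If it goes backward, from $i+1$ to $i$, then $g_j^{-1}$ has law $\nu_i$. Put $\omega_j=\omega g_1\cdots g_j$. The \emph{word} of the $j$-th step is $w_i(\omega_{j-1},g_j)$ in the first case and $w_i(\omega_j,g_j^{-1})^{-1}$ in the second. The product of these words represents
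\[
b_{i_0}(\omega)^{-1}c(\omega,g_1\cdots g_n)\,b_{i_n}(\omega_n).
\]
We say that the path \emph{succeeds} if this element has length at most $\ell\log^2\ell$. The probability of success does not change when the pattern is reversed. For patterns of length $1$ it is at least $1/2$, by Proposition~\ref{prop: short}.

We claim that, for $n\le\log^3\ell$, replacing a backward step by two forward steps lowers the probability of success by at most $2\log^{-4}\ell$.

Let the backward step go from $i-1$ to $i+1$. Generate its label $u^{-1}$ by choosing a uniform special relator $r$, with pieces $(s,t,u)$. Since $st=u^{-1}$ in $\Gamma$, we can replace this step by two steps labelled $s$ and $t$. We obtain a path of the new pattern, except that $s$ and $t$ are not independent.

Suppose that the old path succeeds and that neither path has a long word. By~\ref{iso} there is a set $Q_1$ of at most $m/2$ relators, depending only on the old path, modulo which its product of words equals a word of length at most $\ell\log^2\ell$. Given the old path, $r$ is uniform among at least $1/\lambda$ relators, so $r\in Q_1$ with probability at most $m\lambda$. Let $Q_2$ be the set of face labels in the diagram of the triangle formed by the old step and the two new ones. The probability that $Q_2$ is defined and contains $r$ is $\eta$. Modulo $Q_1\cup Q_2$, the product of the words of the new path equals a word of length at most $\ell\log^2\ell$.

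The point $\omega'$ between the two new steps has law $\mu$ and is independent of all labels, because the action preserves $\mu$. Condition on $\omega'$ and on all labels other than $s$ and $t$. The freely reduced product of the words before $\omega'$ is then a function $\alpha(s)$ of $s$ alone, and that of the words after $\omega'$ is a function $\beta(t)$ of $t$ alone. Replace such a product by the empty word if one of its factors is long. Then $\alpha$ and $\beta$ take values in $W$. In the situation of the previous paragraph, if $r\notin Q_1\cup Q_2$, then $r$ passes the length test of $(\alpha,\beta)$.

By Lemma~\ref{lem: sampling}, a uniform special word passes this test with at least the same conditional probability, up to an error $1/\ell$. Passing implies $|\alpha(s)\beta(t)|\le\ell\log^2\ell$ in $\Gamma$. Changing the law of $(s,t)$ from uniform to $\nu_{i-1}\times\nu_i$ costs at most $3\lambda$ and gives a true random path of the new pattern. For that path the last inequality means success, unless some word is long. Altogether the loss is at most
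\[
Cn\log^{-8}\ell+m\lambda+\eta+1/\ell+3\lambda\le2\log^{-4}\ell ,
\]
which proves the claim.

Every pattern or its reverse has a backward step. By induction, some pattern of length $n=\lceil\log^3\ell\rceil$ succeeds with probability at least $1/4$. This probability equals $\langle P\,1_{X'},1_X\rangle$ in $L^2(\Sigma_0)$, where $P$ is a product of $n$ operators $P_i$ or $P_i^*$, and
\[
X=\{(\omega,b_{i_0}(\omega)):\omega\in\Omega\},\qquad X'=\{(\omega,v): |v^{-1}b_{i_n}(\omega)|\le\ell\log^2\ell\}.
\]
The set $X$ has measure $1$, and $X'$ has measure at most $e^{C\ell\log^2\ell}$. Without non-zero $\Gamma^+$-invariant vectors, Lemma~\ref{lem: gap} would give $1/4\le(4e^{-\theta\ell})^ne^{C\ell\log^2\ell}$, which is false. So $L^2(\Sigma_0)$ contains such a vector.

\subsubsection*{Step~6: The case where relators often reappear.}

Assume $\eta>\log^{-4}\ell$. Fix a corner $i$ and condition on the point $\omega'\in\Omega$ at this corner of the triangle. It has law $\mu$ and is independent of $r$. The two sides at this corner are $\alpha(s)=w_{i-1}(\omega's^{-1},s)$ and $\beta(t)=w_i(\omega',t)$; as before, we replace long words by the empty word. The third side is a geodesic in $\Gamma$, hence in the diagram. So if no side is long, the diagram is admissible for $(\alpha(s),\beta(t),s,t,u)$. By~\eqref{eq: defect} it is defective with probability at most $2/\ell$. We use this at all three corners. With probability at least $\eta-6/\ell$, the diagram has a face labelled $r$ whose piece $s_j$ meets the $j$-th side of the triangle for each $j=0,1,2$.

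Let $\xi=(\omega,v)\in\Sigma_1$ and $x\in S_i$. Call the pair $(\xi,x)$ \emph{matched} if $w_i(\omega,x)$ is not long and, in the Cayley graph of $\Gamma$, the path from $b_i(\omega)$ labelled $w_i(\omega,x)$ meets the path from $v$ labelled $x$. For given $\omega$ and $x$ this holds for at most $(L+1)(\ell+1)\le\ell^3$ elements $v$.

Map a diagram as above to the Cayley graph, sending the start of its $0$-th side to $b_0(\omega)$. Let $v$ be the image of the base vertex of the face labelled $r$, and let $\xi=(\omega,v)$. By the definition of the action on $\Sigma_1$, the three pairs
\[
(\xi,s_0),\qquad(\xi s_0,s_1),\qquad(\xi s_0s_1,s_2)
\]
are matched. So the set $\mathcal M$ of all $(\xi,r)$ with this property has measure at least $\eta-6/\ell$. We call $\xi$, $\xi s_0$ and $\xi s_0s_1$ the vertices of $(\xi,r)$ at the corners $0$, $1$ and $2$.

For $\xi\in\Sigma_1$ put
\[
\sigma_i(\xi)=\nu_{i-1}\{s:(\xi s^{-1},s)\text{ is matched}\}+\nu_i\{t:(\xi,t)\text{ is matched}\}.
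\]
The integral of $\sigma_i$ is at most $2\ell^3$, so the set $X_i=\{\sigma_i\ge\ell^{-5}\}$ has measure at most $2\ell^8$. By~\eqref{eq: mixing}, the proportion of special relators for which both $(\xi s^{-1},s)$ and $(\xi,t)$ are matched is at most $\sigma_i(\xi)(\sigma_i(\xi)+\lambda)$. Hence the elements of $\mathcal M$ whose vertex at the corner $i$ lies outside $X_i$ have measure at most $2\ell^3(\ell^{-5}+\lambda)\le1/\ell$. It follows that, in $L^2(\Sigma_1)$,
\[
\langle P_0\,1_{X_1},1_{X_0}\rangle\ge\eta-8/\ell\ge\tfrac12\log^{-4}\ell .
\]
Without non-zero $\Gamma^+$-invariant vectors, Lemma~\ref{lem: gap} would bound the left side by $8\lambda\ell^8$, which is exponentially small. So $L^2(\Sigma_1)$ contains such a vector.

\subsubsection*{Step~7: Using~\ref{tf} to untwist the cocycle.}

Take the absolute value of the vector found in Step~5 or Step~6 and sum its translates over $\Gamma/\Gamma^+$. Thus, for an ergodic action, $L^2(\Sigma_0)\oplus L^2(\Sigma_1)$ has a non-zero $\Gamma$-invariant vector. By ergodic decomposition the same holds for every p.m.p.\ action, since the invariant vectors of a direct integral form the direct integral of the spaces of invariant vectors. By exhaustion, it remains to untwist $c$ on some invariant set of positive measure.

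Let $\phi\in L^2(\Sigma_\varepsilon)$ be invariant and non-zero. On the invariant set of $\omega$ with $\phi(\omega,\cdot)\ne0$, let $F(\omega)\subset\Gamma$ be the finite non-empty set where $|\phi(\omega,\cdot)|$ is maximal. Then
\[
F(\omega\gamma)=c(\omega,\gamma)^{-1}F(\omega)\,\gamma^\varepsilon .
\]
Suppose $\varepsilon=0$. Since $\Gamma$ is torsion-free, it acts freely by left translation on its finite non-empty subsets. So we can select an element of each such subset equivariantly, and we let $b(\omega)$ be the element selected from $F(\omega)$.

Suppose $\varepsilon=1$. The law of $F(\omega)^{-1}F(\omega)$ is a conjugation invariant finite measure on the countable set of finite subsets of $\Gamma$. Its atoms have finite orbits, so they consist of elements with finite conjugacy classes. By~\ref{tf}, $F(\omega)$ is a single element $b(\omega)$ almost everywhere.

In both cases $b(\omega\gamma)=c(\omega,\gamma)^{-1}b(\omega)\gamma^\varepsilon$. This proves Theorem~\ref{thm: cocycle}.\qed

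\section{Special cases}\label{sec: cases}

We deduce Theorems~\ref{thm: main} and~\ref{thm: ME} by applying Theorem~\ref{thm: cocycle} to three kinds of actions. Here $\Gamma$ is any group that satisfies~\ref{tf} and the conclusion of that theorem. By~\ref{tf}, the only conjugation invariant probability measure on $\Gamma$ is the point mass at the identity.

\subsection{$\Omega$ is finite.}

Let $\Lambda<\Gamma$ have finite index, and let $\rho\colon\Lambda\to\Gamma$ be a homomorphism. Put $\Omega=\Lambda\backslash\Gamma$, and choose a section $\sigma\colon\Omega\to\Gamma$ that sends the trivial coset $\omega_0$ to $1$. Then $c(\omega,\gamma)=\rho(\sigma(\omega)\gamma\sigma(\omega\gamma)^{-1})$ is a cocycle. For $\gamma\in\Lambda$ we get $\rho(\gamma)=c(\omega_0,\gamma)=b(\omega_0)\gamma^\varepsilon b(\omega_0)^{-1}$. Since finite index subgroups have trivial centralizer, this proves Theorem~\ref{thm: ME}(3).

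\subsection{$\Omega$ comes from a coupling.}\label{sub: coupling}

Let $\Sigma$ be a coupling of $\Gamma$ with itself, with one action written on the left and the other on the right. A fundamental domain $\Omega$ of the left action identifies $\Sigma$ with $\Gamma\times\Omega$. The right action takes the form $(g,\omega)\gamma=(g\,c(\omega,\gamma),\omega\gamma)$ for a cocycle $c$. Let $b$ and $\varepsilon$ be given by Theorem~\ref{thm: cocycle}.

The set $\{(b(\omega)^{-1},\omega):\varepsilon(\omega)=0\}$ has finite measure and is invariant under the right action. That action has a fundamental domain and $\Gamma$ is infinite, so the set is null. Thus $\varepsilon=1$, and $\Phi(g,\omega)=g\,b(\omega)$ defines a map $\Phi\colon\Sigma\to\Gamma$ with
\[
\Phi(\gamma\xi\gamma')=\gamma\,\Phi(\xi)\,\gamma' .
\]
If $\Phi'$ is another such map, then $\xi\mapsto\Phi(\xi)^{-1}\Phi'(\xi)$ descends to $\Omega$ and has a conjugation invariant law. So $\Phi'=\Phi$ almost everywhere.

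The existence and uniqueness of $\Phi$ for every self-coupling says that $\Gamma$ is \emph{taut} in the sense of~\cite{BFS13}. Let $\Sigma$ now be a coupling of $\Gamma$ with any countable group $\Lambda$. For a taut group with infinite conjugacy classes, \cite[\S2]{BFS13} provides a homomorphism $\rho\colon\Lambda\to\Gamma$ with finite kernel and image of finite index, together with a map $\Sigma\to\Gamma$ that is equivariant for $\Gamma$ and, through $\rho$, for $\Lambda$. This proves Theorem~\ref{thm: ME}(1).

When the coupling comes from a stable orbit equivalence of free ergodic actions, such an equivariant map makes the actions virtually conjugate~\cite[Lemma~4.18]{Fur11}. Finally, Popa and Vaes~\cite{PV} proved that the crossed product of a free ergodic p.m.p.\ action of a non-elementary hyperbolic group has a unique Cartan subalgebra up to unitary conjugacy. So an isomorphism of crossed products yields an orbit equivalence. This proves Theorem~\ref{thm: ME}(2).

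\subsection{$\Omega=\Gamma\backslash G$ for a lattice envelope $G$.}

The group $G$ is unimodular, so left and right multiplication make it a coupling of $\Gamma$ with itself. Let $\Phi\colon G\to\Gamma$ be the map of Subsection~\ref{sub: coupling}. The function
\[
(g,h)\mapsto\Phi(g)^{-1}\Phi(gh)\Phi(h)^{-1}
\]
descends to the finite measure space $\Gamma\backslash G\times G/\Gamma$. It gets conjugated by $\gamma$ under the measure preserving map $(g,h)\mapsto(g\gamma^{-1},\gamma h)$. So its law is conjugation invariant, and it equals $1$ almost everywhere. Hence $\Phi$ agrees almost everywhere with a continuous homomorphism $G\to\Gamma$~\cite[Appendix~B]{Zimmer}. By equivariance this homomorphism is the identity on $\Gamma$. Its kernel $K$ is an open normal subgroup with $G=K\rtimes\Gamma$. As a fundamental domain for $\Gamma$, the group $K$ has finite Haar measure, and so it is compact. This proves Theorem~\ref{thm: main}.

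\end{document}
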